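\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\BAR}{Bar}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BP}[1]{BP\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Characters and the twistings of Morava E-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

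\begin{document}

\maketitle

\begin{abstract}
Let $E$ be a Morava E-theory with algebraically closed residue field, and $K$ its Morava K-theory. We compute the higher homotopy groups of the space of $E_\infty$ maps from an arbitrary $E_\infty$ ring spectrum to $E$: they are the characters of the $K$-homology of iterated bar constructions. From this we classify all twistings of $E$. For every connective spectrum $X$, the group $[X,gl_1E]$ is the group of algebra maps $K_*\Omega^\infty X\to K_*$. The results hold at all primes and heights.
\end{abstract}

\medskip
The twisted forms of a multiplicative cohomology theory $E$ over a space $Y$ are classified by maps $Y\to BGL_1E$. When $E$ is an $E_\infty$ ring spectrum, classifying them amounts to understanding maps into the spectrum of units $gl_1E$. For $p$-adic K-theory this was achieved in the 1970s \cite{ap,mst}: apart from two low homotopy groups, the spectrum of units is a connective cover of K-theory itself. For Morava E-theory of greater height, maps into $gl_1E$ have been computed only for special sources.

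Fix a prime $p$, an algebraically closed field $k$ of characteristic $p$, and a formal group $\G$ of height $n\geq1$ over $k$. The associated Morava E-theory and K-theory have coefficients
$$E_*=\W(k)[[u_1,\dots,u_{n-1}]][u^{\pm1}]\qquad\text{and}\qquad K_*=E_*/\m=k[u^{\pm1}].$$
For an $E_\infty$ $E$-algebra $B$, write $K_*B=\pi_*(K\wedge_EB)$. A \emph{character} of $B$ is an element of
$$\Char(B):=\Hom_{K_*\text{-alg}}(K_*B,K_*).$$
We use the same notation for an $E_\infty$ ring spectrum or an infinite loop space, with $K_*$ denoting ordinary $K$-homology. Every $E_\infty$ map $f:B\to E$ induces a character $\chi_f$. We call $f\mapsto\chi_f$ the \emph{Hurewicz map}.

Sati and Westerland \cite{sw} twisted $E$ by classes in $H^{n+2}(-;\Z)$ by showing that the Hurewicz map gives an isomorphism
$$[\Sigma^{n+1}H\Z,gl_1E]\cong\Char(K(\Z,n+1))\cong\Z_p.$$
Their proof uses Goerss-Hopkins obstruction theory \cite{gh}. It depends on a special feature of $K_*K(\Z,n+1)$: this algebra is ind-\'etale, so that every obstruction group vanishes. We will show that the isomorphism is an instance of a general theorem, which requires no flatness, smoothness, evenness or finiteness hypothesis.

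If $R$ is an algebra with an augmentation $f:R\to E$, its bar construction $\BAR(R)=E\wedge_RE$ is again an augmented algebra, so the construction can be iterated.

\paragraph{Theorem 1.}
{\it Let $R$ be any $E_\infty$ $E$-algebra, and $f:R\to E$ a map of such algebras. For every $j\geq1$, the Hurewicz map is an isomorphism
$$\pi_j(\Map(R,E),f)\cong\Char(\BAR^j(R)).$$
If $g:R\to E$ is a second map, the homotopy classes of paths from $f$ to $g$ correspond bijectively to the characters of $E\wedge_RE$, where $R$ acts on the two factors through $f$ and $g$.}

\vspace{2mm}
The group structure on the right is convolution. Maps out of an $E_\infty$ ring spectrum $R$ are covered by applying the theorem to $E\wedge R$. Thus Morava K-homology determines when two $E_\infty$ maps to $E$ are homotopic, and determines every homotopy group of every component of the mapping space. Applying this to group rings leads to the classification of twistings:

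\paragraph{Theorem 2.}
{\it For every connective spectrum $X$, the Hurewicz map is an isomorphism
$$[X,gl_1E]\cong\Hom_{K_*\text{-alg}}(K_*\Omega^\infty X,K_*).$$
In particular, the twistings of $E$ over a pointed connected space $Y$ are given by
$$[Y,BGL_1E]\cong\Char(\Omega^{\infty+1}\Sigma^\infty Y).$$}

The first isomorphism characterizes $gl_1E$ in terms of Morava K-theory alone. There is also a version over finite residue fields (Proposition \ref{finite_prop}). Madsen, Snaith and Tornehave \cite{mst} showed that infinite loop maps between the spaces of K-theory can be recognized by their compatibility with transfers. We obtain such a criterion at every height, and for every source:

\paragraph{Theorem 3.}
{\it Let $X$ be a connective spectrum. A map of spaces $\Omega^\infty X\to GL_1E$ is homotopic to an infinite loop map if and only if it commutes with transfers for finite coverings. The corresponding map of spectra is then unique up to homotopy.}

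\vspace{2mm}
The closest earlier work is the chromatic Nullstellensatz of Burklund, Schlank and Yuan \cite{bsy}. They prove that every nonzero $K(n)$-local $E_\infty$ ring maps to some algebraically closed Morava E-theory. They deduce that $E$ has $E_\infty$ complex orientations, and compute $[\Sigma^mH\Z,gl_1E]$ for all $m\geq0$, a result announced earlier by Hopkins and Lurie. Maps from $\pi$-finite spectra to $gl_1E$ are studied in \cite{hl,bcsy}, and the strict units of $TMF$ are computed in \cite{ll}. Balderrama \cite{bal} constructs $E_\infty$ maps out of smooth even algebras at heights at most $2$. We know of no earlier computation that applies to all $R$, or to all $X$.

We do not use the Nullstellensatz. We do use one of its ingredients, the cofreeness of the Lubin-Tate ring, due to Burklund-Schlank-Yuan and to Rezk \cite{bsy,rezk}. It says that the Hurewicz map is bijective for the free algebra on one even generator. Our strategy is to build $R$ from cells, as in \cite{bsy}, and to lift characters one cell at a time. For a general algebra this fails (Remark \ref{sharp_rem}). After one bar construction, however, the algebras carry coproducts, and these allow us to determine the form of every differential in the spectral sequence of a cell attachment. That style of argument is classical. It was used for fibrations of H-spaces in ordinary homology by Moore-Smith \cite{ms} (see also Goerss-Lannes-Morel \cite{glm}), and in Morava K-theory by Ravenel-Wilson \cite{rw}. The shape of Theorem 1 resembles To\"en's description of the homotopy groups of affine stacks \cite{toen}.

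The last section contains examples. We classify the $E_\infty$ orientations of $E$ by any infinite loop Thom spectrum, and answer a question of Chatham, Hahn and Yuan \cite{chy} over algebraically closed fields. We also factor the twisting by $H^{n+2}$ through a suspension of $\BP{n-1}$. This is an E-theory analogue of a conjecture in \cite{sw}; the conjecture itself concerns $gl_1\BP{n}$, and is not settled here.

\tableofcontents

\section{Algebras and their characters}

\subsection{Morava K-homology}

From now on, \emph{module} and \emph{algebra} mean $K(n)$-local $E$-module and $K(n)$-local $E_\infty$ $E$-algebra. Smash products are taken over $E$, and all constructions are $K(n)$-localized. Nothing is lost, since localization changes neither $K_*B$ nor $\Map(B,E)$. For a space $Z$, we write $E[Z]$ for the localization of $E\wedge_{\Sph}\Sigma^\infty Z_+$.

We take $K$ to be any $A_\infty$ $E$-algebra with $K_*=E_*/\m$; see \cite{ang} for their existence. The functor $K_*$ detects equivalences of modules and commutes with filtered colimits. It has an associative K\"unneth isomorphism $K_*M\otimes K_*N\cong K_*(M\wedge N)$. We regard $K_*$-modules as $\Z/2$-graded $k$-vector spaces, with the usual sign conventions. Characters preserve degree, so they vanish on odd elements.

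Since $K$ need not be homotopy commutative, the ring $K_*B$ need not be commutative. Call a class in $K_*M$ \emph{integral} if it comes from $\pi_*M$. The symmetry of $M\wedge N$ carries $a\otimes b$ to $\pm b\otimes a$ whenever $a$ or $b$ is integral. Consequently integral classes are central in $K_*B$, in the graded sense. Likewise, multiplication in $K_*(B\wedge B')$ by a tensor product of integral classes is given by the usual formula. We will use no other commutativity, and so the prime $2$ needs no separate treatment.

\subsection{Paths and bar constructions} \label{bar_section}

Let $R$ be an algebra equipped with two maps $f,g:R\to E$, and put $T(R)=E\wedge_RE$. This is a pushout of algebras, so $\Map(T(R),E)$ is the space of paths from $f$ to $g$. The functor $T$ preserves colimits of algebras over $E\times E$, and $T(E)=E$.

When $f=g$, the algebra $T(R)=\BAR(R)$ is the suspension of $R$ among augmented algebras. Its augmentation is the constant path. It is a cogroup object, with coproduct induced by the pinch map of the circle, and so $K_*\BAR(R)$ is a coalgebra. We have
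\begin{equation} \label{loop_eqn}
\pi_j(\Map(R,E),f)=\pi_0\Map(\BAR^j(R),E),
\end{equation}
and the Hurewicz map carries the product in this group to convolution. If $I$ is the augmentation ideal of $R$, there is a natural map of modules $\Sigma I\to\BAR(R)$. It commutes with pinch maps, so the classes in its image are primitive.

\begin{lem} \label{conil_lem}
The coalgebra $K_*\BAR(R)$ is conilpotent: each element of its augmentation ideal is killed by some iterate of the reduced coproduct.
\end{lem}

\begin{proof}
Regard $R$ as an increasingly filtered augmented algebra, equal to $E$ in stage $0$ and to $R$ in all later stages. Its bar construction is a filtered cogroup with colimit $\BAR(R)$ and zeroth stage $E$. The augmentation ideal $J$ of this cogroup vanishes in stage $0$, so $J^{\wedge(s+1)}$ vanishes in stages $\leq s$. Hence the iterated reduced coproduct $J\to J^{\wedge(s+1)}$ vanishes on stage $s$.
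\end{proof}

Next let $A\to B$ be a map of augmented algebras, and assume that $K_*A$ is spanned by integral classes. The skeletal filtration of the simplicial algebra $C_\bullet=B\wedge A^{\wedge\bullet}$ gives the strongly convergent bar spectral sequence
\begin{equation} \label{ss_eqn}
\EE^2_s=\Tor_s^{K_*A}(K_*B,k)\implies K_*(B\wedge_AE),\qquad d^r:\EE^r_s\to\EE^r_{s-r}.
\end{equation}
The term $\EE^1$ is the normalized bar complex. With the shuffle product, this is a spectral sequence of algebras. Parity will always refer to the total degree.

If $A\to B$ is obtained by applying $\BAR$ to a map of augmented algebras, then $C_\bullet$ is a simplicial cogroup. By the Eilenberg-Zilber and K\"unneth theorems, the spectral sequence of $C_\bullet\wedge C_\bullet$ is $\EE^r\otimes\EE^r$ for $r\geq2$. Thus each of these pages is also a differential coalgebra. The coproduct on $\EE^2$ is induced by the Alexander-Whitney map.

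\subsection{Free algebras}

Let $F_m=\Sym(\Sigma^mE)$ be the free algebra on a class of degree $m$, augmented by sending this class to $0$. Then $\BAR(F_m)=F_{m+1}$, and $F_m$ depends only on the parity of $m$. We quote the following.

\begin{thm}[Strickland; Burklund-Schlank-Yuan, Rezk] \label{cofree_thm}
The ring $K_*F_0$ is a polynomial algebra on even integral classes. The Hurewicz map
$$\pi_0E=\pi_0\Map(F_0,E)\to\Char(F_0)$$
is a bijection.
\end{thm}

The first statement is proved in \cite{str}. The second is the cofreeness theorem, \cite[Theorem 3.4]{bsy} or \cite{rezk}, applied to the free algebra on one generator over the monad of power operations. Since $F_0\simeq\BAR^2(F_0)$, the ring $K_*F_0$ is a commutative and cocommutative Hopf algebra.

\begin{lem} \label{free_lem}
The ring $K_*F_1$ is the exterior algebra $\Lambda(U)$ on a vector space $U$ of odd, integral, primitive classes. The Hurewicz map $\pi_mE\to\Char(F_m)$ is a bijection for every $m$.
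\end{lem}

\begin{proof}
Apply \eqref{ss_eqn} to $F_1=E\wedge_{F_0}E$. The term $\EE^2$ is exterior on the suspensions $z_i$ of the polynomial generators of $K_*F_0$. These lie in filtration $1$, so the spectral sequence collapses. The $z_i$ are odd, integral and primitive, and their square-free monomials form a basis of $K_*F_1$.

Since this basis is integral, $F_1$ is the localization of a free module, and so $\pi_*F_1$ is torsion-free. Odd classes in $\pi_*F_1$ therefore square to zero, even if $p=2$. This proves the first claim. The second is Theorem \ref{cofree_thm} if $m$ is even. If $m$ is odd, both sides consist of one element.
\end{proof}

\subsection{Hopf algebras}

We need two standard pieces of algebra. The first is a form of Radford's freeness theorem \cite{rad}.

\begin{lem} \label{radford_lem}
Let $N$ be a conilpotent coalgebra with grouplike element $1$. Suppose that a Hopf algebra $\Lambda$ acts on $N$ on the right, and that the action $N\otimes\Lambda\to N$ is a map of coalgebras. If $\lambda\mapsto1\cdot\lambda$ is injective, then $N$ is a free $\Lambda$-module.
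\end{lem}

\begin{proof}
Regard $\Lambda$ as a subcoalgebra of $N$. Let $N_0\subsetneq N$ be a $\Lambda$-submodule which is also a right $N$-subcomodule. Write $\rho$ for the coaction on $Q=N/N_0$, and put $Q'=\rho^{-1}(Q\otimes\Lambda)$. By conilpotence $Q$ contains a nonzero $v$ with $\rho(v)=v\otimes1$, so $Q'\neq0$.

Coassociativity gives $\rho(Q')\subseteq Q'\otimes\Lambda$. The formula $\rho(v\lambda)=\rho(v)\Delta(\lambda)$ shows that $Q'$ is a $\Lambda$-submodule, and indeed a Hopf module over $\Lambda$. It is therefore free, by the fundamental theorem of Hopf modules. Replace $N_0$ by the preimage of $Q'$, and continue transfinitely. Starting with $N_0=0$, we obtain a well-ordered filtration of $N$ with free quotients.
\end{proof}

\begin{lem} \label{hopf_lem}
Let $P$ be a commutative Hopf algebra over $k$, concentrated in even degree.
\begin{enumerate}
\item Every character of a Hopf subalgebra of $P$ extends to $P$. An element of $P$ which is killed by every character is nilpotent.
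\item If $P$ is reduced and cocommutative, and $\bar P$ is a quotient Hopf algebra of $P$, then the algebra $\Tor^P(\bar P,k)$ is generated by $\Tor_1$.
\end{enumerate}
\end{lem}

\begin{proof}
A commutative Hopf algebra is the directed union of its finitely generated Hopf subalgebras, and is faithfully flat over every Hopf subalgebra \cite[3.3, 14.1]{wat}. If $P'\subseteq P''$ are Hopf subalgebras with $P''$ finitely generated over $P'$, the fiber of $P''$ over a character of $P'$ is thus a nonzero finitely generated $k$-algebra. It has a character, since $k$ is algebraically closed. Zorn's lemma gives the first assertion of (1). The second follows by applying Hilbert's Nullstellensatz to a finitely generated Hopf subalgebra containing the element.

In (2), we have $\bar P=P\otimes_{P'}k$ for some Hopf subalgebra $P'$ \cite[16.3]{wat}. By flatness, $\Tor^P(\bar P,k)=\Tor^{P'}(k,k)$. As $P'$ is reduced and $k$ is perfect, $P'$ is a directed union of smooth Hopf algebras \cite[11.6]{wat}. For each of these, $\Tor(k,k)$ is the exterior algebra on $\Tor_1$.
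\end{proof}

\section{Attaching a cell} \label{cell_section}

Let $F_m\to R$ be a map of augmented algebras, and let $R'=R\wedge_{F_m}E$. Put
$$A=\BAR(F_m),\qquad B=\BAR(R),\qquad C=\BAR(R'),\qquad H=\BAR(E\wedge_{F_m}E).$$
Since $\BAR$ preserves pushouts, $C=B\wedge_AE$ and $H=E\wedge_AE$. Also $A=F_{m+1}$ and $H=F_{m+2}$ are free. The augmentation of $R$ induces a map of cogroups $q:C\to H$, whose restriction to $B$ factors through $E$. This section proves the following exactness statement.

\begin{prop} \label{exact_prop}
Let $\chi$ be a character of $C$ whose restriction to $K_*B$ is the augmentation. Then $\chi=\chi'\circ q_*$ for some character $\chi'$ of $H$.
\end{prop}

There are two cases, according to the parity of the generator of $A$. In both we use the spectral sequence \eqref{ss_eqn} converging to $K_*C$.

\subsection{An even generator}

\begin{lem} \label{even_lem}
If $m+1$ is even, the algebra $K_*C$ is generated by the image of $K_*B$ together with odd elements.
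\end{lem}

\begin{proof}
Here $P=K_*A$ is polynomial. Its image $\bar P$ in $K_*B$ is a quotient bialgebra of $P$, and is a Hopf algebra because it is conilpotent. The elements of $\bar P$ are integral, so the multiplication $K_*B\otimes\bar P\to K_*B$ is a map of coalgebras. By Lemmas \ref{conil_lem} and \ref{radford_lem}, $K_*B$ is free over $\bar P$. Therefore
$$\EE^2=K_*B\otimes_{\bar P}\Tor^P(\bar P,k).$$
By Lemma \ref{hopf_lem}(2), this algebra is generated by $\EE^2_0$ and the image of $\Tor_1^P(\bar P,k)$. The latter consists of odd elements. All these generators lie in filtration at most $1$, so they are permanent cycles, and the spectral sequence collapses. The lemma follows by induction on the filtration.
\end{proof}

In this case a character of $C$ is determined by its restriction to $K_*B$. So the character $\chi$ of Proposition \ref{exact_prop} is the augmentation, and we may take $\chi'$ to be the augmentation too.

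\subsection{An odd generator}

Now suppose that $m+1$ is odd, so that $K_*A=\Lambda(U)$. Let $V$ be a copy of $U$, placed in filtration $1$; its elements are even. Then
$$\Tor^{\Lambda(U)}(k,k)=\Gamma(V)$$
is the divided power algebra, with $\Delta\gamma_a(y)=\sum_{b+c=a}\gamma_b(y)\otimes\gamma_c(y)$ for $y\in V$. Since it is even, the bar spectral sequence for $H$ collapses. The map $q$ therefore induces maps $q_*:\EE^r\to\Gamma(V)$ with $q_*d^r=0$.

The Koszul complex $K_*B\otimes\Gamma(V)$ sits inside the bar complex $\EE^1$, as the span of the symmetric tensors in the suspensions of elements of $U$. Its inclusion is a homology isomorphism. The elements of $U$ are integral and primitive, so the shuffle product and the Alexander-Whitney coproduct restrict to the usual product and coproduct on this tensor product. We replace $\EE^1$ by the Koszul complex.

If $h$ is a power of $p$, let $\Gamma_{<h}(y)$ be the Hopf subalgebra of $\Gamma(y)$ spanned by the $\gamma_a(y)$ with $a<h$.

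\begin{lem} \label{page_lem}
For each $r\geq1$ there is an isomorphism of algebras and of coalgebras
$$\EE^r\cong B^r\otimes\Gamma^r,\qquad\Gamma^r=\Gamma(V_r)\otimes\bigotimes_\alpha\Gamma_{<h_\alpha}(w_\alpha)\subseteq\Gamma(V).$$
Here $B^r=\EE^r_0$ is a quotient of $K_*B$, the $w_\alpha$ form a basis of a complement to a subspace $V_r\subseteq V$, and each $h_\alpha<r$ is a power of $p$. The map $q_*$ is the augmentation of $B^r$ tensored with the inclusion of $\Gamma^r$.
\end{lem}

\begin{proof}
For $r=1$ we take $V_1=V$. Assume the statement for $r$, and write $d=d^r$.

\emph{Step 1: the differential into filtration zero.} Let $\tau:\Gamma^r\to B^r$ be the component of $d$ which lands in filtration $0$; it is zero except in filtration $r$. Since $d$ vanishes in filtrations below $r$, the Leibniz rule shows that $\tau$ kills decomposable elements. The algebra generators of the truncated factors lie in filtrations below $r$. The generators of $\Gamma(V_r)$ are the $\gamma_{p^j}(y)$.

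Thus $\tau=0$ unless $r$ is a power of $p$. If $r$ is a power of $p$, then $\tau$ is determined by the map $y\mapsto\tau(\gamma_r(y))$ on $V_r$. This map is additive, and multiplying $y$ by $c\in k$ multiplies its value by $c^r$. Let $V_{r+1}$ be its kernel, and let $\{y_i\}$ be a basis of a complement to $V_{r+1}$ in $V_r$. As $k$ is perfect, the odd elements
$$\tau_i:=\tau(\gamma_r(y_i))\in B^r$$
are linearly independent. If $r$ is not a power of $p$, put $V_{r+1}=V_r$; there are then no $y_i$.

\emph{Step 2: the whole differential.} The coaction $\rho=(1\otimes q_*)\Delta:\EE^r\to\EE^r\otimes\Gamma(V)$ satisfies $\rho d=(d\otimes1)\rho$. Its composite with the projection to $\EE^r_0\otimes\Gamma(V)$ is the inclusion of $B^r\otimes\Gamma^r$. Hence
$$d(b\otimes\gamma)=(-1)^{|b|}\sum b\,\tau(\gamma')\otimes\gamma'',\qquad\text{where }\Delta\gamma=\sum\gamma'\otimes\gamma''.$$
By Step 1, this says that
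\begin{equation} \label{diff_eqn}
d(b\otimes\gamma)=(-1)^{|b|}\sum_ib\tau_i\otimes\partial_i\gamma.
\end{equation}
Here $\partial_i$ carries $\gamma_a(y_i)$ to $\gamma_{a-r}(y_i)$, read as $0$ if $a<r$, and acts as the identity on the other tensor factors of $\Gamma^r$.

\emph{Step 3: freeness.} Apply $d^2=0$ to $\gamma_{2r}(y_i)$ and to $\gamma_r(y_i)\gamma_r(y_j)$. We find that $\tau_i^2=0$ and $\tau_i\tau_j=-\tau_j\tau_i$. So the exterior algebra $\Lambda$ on the $\tau_i$ acts on $B^r$ on the right. Next apply $\Delta d=d\Delta$ to $b\otimes\gamma_r(y_i)$, where $\Delta b=\sum b'\otimes b''$. This gives
$$\Delta(b\tau_i)=\sum\big((-1)^{|b''|}b'\tau_i\otimes b''+b'\otimes b''\tau_i\big).$$
Thus the action is a map of coalgebras, when $\Lambda$ is made into a Hopf algebra with the $\tau_i$ primitive. The coalgebra map $\Lambda\to B^r$ is injective on primitives, since these are spanned by the $\tau_i$. It is therefore injective. The coalgebra $B^r$ is a quotient of $K_*B$, so it is conilpotent. By Lemma \ref{radford_lem}, $B^r$ is free over $\Lambda$.

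\emph{Step 4: homology.} The complex $\Lambda(\tau_i)\otimes\Gamma(y_i)$, with differential $\tau_i\partial_i$, has homology $\Gamma_{<r}(y_i)$, on which $\tau_i$ acts as zero. By \eqref{diff_eqn}, $\EE^r$ is obtained by tensoring these complexes with one another and with the remaining factors of $\Gamma^r$, and then applying the exact functor $B^r\otimes_\Lambda-$. Therefore
$$\EE^{r+1}=(B^r\otimes_\Lambda k)\otimes\Gamma^{r+1},$$
where $\Gamma^{r+1}$ is obtained from $\Gamma^r$ by replacing each $\Gamma(y_i)$ with $\Gamma_{<r}(y_i)$. This page is a quotient of $B^r\otimes\Gamma^{r+1}$, which is a subalgebra and a subcoalgebra of $\EE^r$ consisting of cycles. So the product, the coproduct and $q_*$ are as claimed.
\end{proof}

\begin{lem} \label{odd_lem}
If $m+1$ is odd, the kernel of $q_*:K_*C\to K_*H$ is $I\cdot K_*C$, where $I$ is the augmentation ideal of $K_*B$.
\end{lem}

\begin{proof}
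Certainly $q_*$ kills $I\cdot K_*C$. In each filtration the subspaces $\Gamma^r\subseteq\Gamma(V)$ are eventually constant. Lemma \ref{page_lem} thus gives $\EE^\infty=B^\infty\otimes\Gamma^\infty$ with $\Gamma^\infty\subseteq\Gamma(V)$, and the kernel of $q_*:\EE^\infty\to\Gamma(V)$ is $I\cdot\EE^\infty$.

Suppose that $c\in K_*C$ has filtration $s$ and that $q_*c=0$. Its leading term lies in $I\cdot\EE^\infty_s$. After subtracting an element of $I\cdot K_*C$, we may assume that $c$ has filtration $s-1$. We conclude by induction on $s$.
\end{proof}

\noindent{\it Proof of Proposition \ref{exact_prop}.}
Only the odd case remains. By Lemma \ref{odd_lem}, $\chi$ factors through the image of $q_*$. This image is a conilpotent sub-bialgebra, and hence a Hopf subalgebra, of the even commutative Hopf algebra $K_*H$. By Lemma \ref{hopf_lem}(1), the character extends to $K_*H$.
\qed

\section{Maps into Morava E-theory}

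\subsection{Lifting characters}

Both the injectivity and the surjectivity in Theorem 1 come from one lifting property. Recall the functor $T$ of section \ref{bar_section}.

\begin{prop} \label{lift_prop}
Let $R\to R'$ be a map of algebras over $E\times E$, and let $\omega:T(R)\to E$ be a map of algebras. Suppose that $\chi$ is a character of $T(R')$ which restricts to $\chi_\omega$. Then $\omega$ extends to a map $\omega':T(R')\to E$ with $\chi_{\omega'}=\chi$.
\end{prop}

\begin{proof}
A map of algebras has the right lifting property with respect to all the augmentations $F_m\to E$ exactly when its fiber has no homotopy, that is, when it is an equivalence. By the small object argument, $R\to R'$ is therefore a transfinite composite of pushouts $R_\alpha\to R_{\alpha+1}$ of these augmentations. We extend $\omega$ over $T(R_\alpha)$ by induction, arranging at each stage that its character is the restriction of $\chi$.

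At a limit ordinal, $T(R_\lambda)$ is the colimit of the preceding $T(R_\alpha)$. The successive extensions then define a map on $T(R_\lambda)$. It has the right character, because $K_*$ commutes with filtered colimits. So we may assume that $R'=R\wedge_{F_m}E$.

In this case $T(R')=T(R)\wedge_AE$, where $A=T(F_m)=F_{m+1}$. The map $A\to T(R')$ factors through the augmentation of $A$. As $\chi_\omega$ is the restriction of $\chi$, the character of $\omega|_A$ is the augmentation. By Lemma \ref{free_lem}, $\omega|_A$ is homotopic to the augmentation. Hence $\omega$ has some extension $\omega_0:T(R')\to E$.

Now $\omega_0$ is a path between the two maps $R'\to E$. Use it to identify them. This identifies $T$ with $\BAR$ on all algebras over $R'$, in such a way that $\omega_0$ and $\omega$ become the augmentations of $C=\BAR(R')$ and $B=\BAR(R)$. We are then in the situation of section \ref{cell_section}, and $\chi$ restricts to the augmentation of $K_*B$.

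By Proposition \ref{exact_prop}, $\chi=\chi'\circ q_*$ for a character $\chi'$ of the free algebra $H$. By Lemma \ref{free_lem}, $\chi'$ is the character of a map $\eta:H\to E$. The composite $\omega'=\eta q$ has character $\chi$. Its restriction to $B$ is the augmentation $\omega$, since $q|_B$ factors through $E$.
\end{proof}

\noindent{\it Proof of Theorem 1.}
Given $f,g:R\to E$, we must show that
\begin{equation} \label{hur_eqn}
\pi_0\Map(T(R),E)\to\Char(T(R))
\end{equation}
is a bijection. Surjectivity is Proposition \ref{lift_prop} for the unit $E\to R$.

For injectivity, let $\omega$ and $\omega_0$ have the same character. Use $\omega_0$ to identify $f$ with $g$, so that $\omega_0$ becomes the augmentation of $T(R)=\BAR(R)$. Apply Proposition \ref{lift_prop} to the map $f:R\to E$, to $\omega$, and to the unique character of $T(E)=E$. It shows that $\omega$ factors through the augmentation $\BAR(R)\to E$. So $\omega\simeq\omega_0$.

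The statement about $\pi_j$ follows from \eqref{loop_eqn}, by applying \eqref{hur_eqn} to $\BAR^{j-1}(R)$.
\qed

\begin{rem} \label{sharp_rem}
Theorem 1 does not extend to $j=0$. Write $E[s,t]$ for the monoid algebra of $\mathbb{N}^2$, and let $R$ be the pullback of $E[s^{\pm1},t]\to E[s^{\pm1},t^{\pm1}]\leftarrow E[s,t^{\pm1}]$. Then $K_0R=k[s,t]$, and $s$ acts surjectively on $K_1R$. So there is a character which kills $s$ and $t$. It does not come from a map $f:R\to E$. Indeed the module $R/(s,t)$ is zero, while its base change along such an $f$ would have nonzero $K$-homology.
\end{rem}

\subsection{Power operations}

For any module $M$ we have $\Sym(M)=\BAR(\Sym(\Sigma^{-1}M))$. Theorem 1 therefore extends the cofreeness theorem to all free algebras:

\begin{cor} \label{sym_cor}
For every module $M$, the Hurewicz map $[M,E]_E\to\Char(\Sym(M))$ is a bijection. In particular, for every spectrum $Y$,
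$$E^0(Y)\cong\Hom_{K_*\text{-alg}}\Big(\bigoplus_{m\geq0}K_*(Y^{\wedge m}_{h\Sigma_m}),K_*\Big).$$
\end{cor}

Let $B$ be an algebra, with structure map $\theta:\Sym(B)\to B$. A map of modules $\phi:B\to E$ extends to a map of algebras $\tilde\phi:\Sym(B)\to E$. We call $\phi$ an \emph{$H_\infty$ map} if $\tilde\phi\simeq\phi\theta$ as maps of modules. Such a map is multiplicative up to homotopy, so it has a character $\chi_\phi$.

\begin{prop} \label{hinf_prop}
Two $H_\infty$ maps $B\to E$ with the same character are homotopic as maps of modules. If the Hurewicz map $\pi_0\Map(B,E)\to\Char(B)$ is a bijection, then every $H_\infty$ map $B\to E$ underlies a unique homotopy class of $E_\infty$ maps.
\end{prop}

\begin{proof}
The character of $\tilde\phi$ is $\chi_\phi\circ\theta_*$, and it determines $\phi$ by Corollary \ref{sym_cor}. For the second claim, there is a unique $E_\infty$ map with character $\chi_\phi$. By the first claim its underlying map is $\phi$.
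\end{proof}

\section{Twistings of Morava E-theory}

\subsection{The classification}

The functor $X\mapsto E[\Omega^\infty X]$, from connective spectra to algebras, is left adjoint to $gl_1$ \cite{abghr}. In particular it preserves pushouts, and $[X,gl_1E]=\pi_0\Map(E[\Omega^\infty X],E)$.

\vspace{2mm}
\noindent{\it Proof of Theorem 2.}
If $\pi_0X=0$, then $E[\Omega^\infty X]=\BAR(E[\Omega^\infty\Sigma^{-1}X])$, and the result is a case of Theorem 1. It also holds for the sphere spectrum $\Sph$. Indeed $E[\Omega^\infty\Sph]$ is obtained from $F_0$ by inverting the generator, so Theorem \ref{cofree_thm} applies.

In general, write $M=\pi_0X$ and $X_1=\tau_{\geq1}X$. The classes of the components of $\Omega^\infty X$ are integral, so $K_*\Omega^\infty X=k[M]\otimes K_*\Omega^\infty X_1$ as algebras. Thus
$$\Char(\Omega^\infty X)=\Hom(M,k^\times)\times\Char(\Omega^\infty X_1).$$
Let $G$ be the fiber of the reduction map $gl_1E\to Hk^\times$. Then $G$ is $p$-complete and $k^\times$ is uniquely $p$-divisible, so $gl_1E\simeq Hk^\times\vee G$. Hence
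$$[X,gl_1E]=\Hom(M,k^\times)\times[X,G],$$
while $[X_1,G]\cong\Char(\Omega^\infty X_1)$ by the connected case. So the theorem holds for $X$ if and only if the restriction $[X,G]\to[X_1,G]$ is bijective. For this it suffices to show that
\begin{equation} \label{HM_eqn}
[HM,G]=0=[HM,\Sigma G].
\end{equation}
Using a free resolution of $M$, we are reduced to showing that $[\Sigma^iH\Z,G]=0$ for $i=-1,0,1$.

For $i=1$ this group is $\Char(S^1)$, which is trivial. For the others, put $\Sph_1=\tau_{\geq1}\Sph$ and consider the exact sequence
$$[\Sigma\Sph_1,G]\to[H\Z,G]\to[\Sph,G]\to[\Sph_1,G]\to[H\Z,\Sigma G]\to[\Sph,\Sigma G]=0.$$
The map $[\Sph,G]\to[\Sph_1,G]$ is bijective, since the theorem holds for $\Sph$. The first group is $\Char(\Omega^\infty\Sigma\Sph_1)$. There is an equivalence of spaces $\Omega^\infty\Sigma\Sph\simeq S^1\times\Omega^\infty\Sigma\Sph_1$, so $K_*\Omega^\infty\Sigma\Sph_1$ is a subalgebra of $K_*\Omega^\infty\Sigma\Sph$. The latter is the exterior algebra $K_*F_1$, because
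$$E[\Omega^\infty\Sigma\Sph]=\BAR(E[\Omega^\infty\Sph])\simeq\BAR(F_0).$$
Every element of its augmentation ideal is nilpotent, so the subalgebra has only one character. This proves \eqref{HM_eqn}.

Finally, for a pointed connected space $Y$ we have $[Y,BGL_1E]=[\Sigma^{-1}\Sigma^\infty Y,gl_1E]$, and $\Sigma^{-1}\Sigma^\infty Y$ is connective.
\qed

\vspace{2mm}
\noindent{\it Proof of Theorem 3.}
Put $Z=\Omega^\infty X$. The transfer for the universal $m$-fold covering is the structure map $Z^m_{h\Sigma_m}\to Z$. So a map $Z\to GL_1E$ commutes with transfers exactly when it commutes up to homotopy with these structure maps, for all $m\geq0$. Infinite loop maps do so. Conversely, the adjoint $E[Z]\to E$ of such a map is an $H_\infty$ map. Theorem 2 and Proposition \ref{hinf_prop} now give the result.
\qed

\subsection{Finite residue fields}

Suppose that $k$ is the algebraic closure of a finite field $k'$ over which $\G$ is defined. Let $E'$ and $K'$ be the theories over $k'$, and take $K=E\wedge_{E'}K'$. The Frobenius element $\sigma$ of $\mathrm{Gal}(k/k')$ acts on $E$ as an $E_\infty$ $E'$-algebra \cite{gh}. It acts on characters through its action on their values.

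\begin{prop} \label{finite_prop}
For every connective spectrum $X$, there is a short exact sequence
$$0\to\Char(\Omega^\infty\Sigma X)_\sigma\to[X,gl_1E']\to\Hom_{K'_*\text{-alg}}(K'_*\Omega^\infty X,K'_*)\to0,$$
where the subscript denotes coinvariants.
\end{prop}

\begin{proof}
The endomorphism $\sigma-1$ is surjective on $k$ and on $k^\times$. By successive approximation modulo powers of $\m$, it is surjective on each $\pi_igl_1E$, and its kernel there is $\pi_igl_1E'$. So $gl_1E'$ is the fiber of $\sigma-1$ on $gl_1E$. Map $X$ into this fiber sequence, and apply Theorem 2 to $X$ and to $\Sigma X$. The $\sigma$-invariant characters are those defined over $k'$.
\end{proof}

In particular, over a finite field it remains true that every character comes from a map of spectra.

\section{Applications and examples}

\subsection{Eilenberg-MacLane spaces and connective K-theory}

\begin{exmp} \label{EM_exmp}
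By \cite{rw,jw}, the augmentation ideal of $K_*K(\Z,m)$ consists of nilpotent elements for $1\leq m\leq n$, and is zero for $m>n+1$. For $m=n+1$, the algebra is that of locally constant functions on $\Z_p$. Theorem 2 gives
$$[\Sigma^mH\Z,gl_1E]=\begin{cases}k^\times,&m=0,\\ \Z_p,&m=n+1,\\ 0,&\text{for all other }m>0.\end{cases}$$
This recovers the twistings of \cite{sw}, and also the computation of the strict units in \cite{bsy}.
\end{exmp}

\begin{exmp}
The characters of $BU\langle2j\rangle=\Omega^\infty\Sigma^{2j}ku$ were determined for $j\leq3$ by Ando-Hopkins-Strickland \cite{ahs1}. We conclude that $[\Sigma^2ku,gl_1E]$ is the group $1+xk[[x]]$ of functions on $\G$ which equal $1$ at the origin. Similarly, $[\Sigma^4ku,gl_1E]$ is the group of normalized symmetric $2$-cocycles on $\G$ with values in $\G_m$, and $[\Sigma^6ku,gl_1E]$ is the group of cubical structures on the trivial line bundle over $\G$. Only the formal group over the residue field enters these answers.
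\end{exmp}

\subsection{Orientations}

\begin{cor}
Let $X$ be a connective spectrum with $\pi_0X=0$, and let $M\xi$ be the Thom spectrum of a map $\xi:X\to\Sigma gl_1\Sph$. Then the Hurewicz map
$$\pi_0\Map_{E_\infty}(M\xi,E)\to\Hom_{K_*\text{-alg}}(K_*M\xi,K_*)$$
is a bijection. Every $H_\infty$ map $M\xi\to E$ underlies a unique homotopy class of $E_\infty$ maps.
\end{cor}

\begin{proof}
Let $R=E[\Omega^\infty\Sigma^{-1}X]$. The base change of $M\xi$ to $E$ is $E\wedge_RE$, where the two maps $R\to E$ are the augmentation and the adjoint of $\Sigma^{-1}\xi$ \cite{abghr}. Apply the statement about paths in Theorem 1, and then Proposition \ref{hinf_prop}.
\end{proof}

This applies, for example, to $MO\langle m\rangle$ and $MU\langle2m\rangle$ for all $m\geq1$. By \cite{ahs1}, it shows that the $E_\infty$ maps $MU\langle6\rangle\to E$ correspond to the cubical structures on the ideal sheaf of the origin in $\G$. The $H_\infty$ orientations by $MU$, $MSU$ and $MU\langle6\rangle$ were described in \cite{ando,zhu,ahs2}; the corollary shows that all of them are $E_\infty$.

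\subsection{Wilson spaces}

Put $\nu=(p^n-1)/(p-1)$ and $W=\Omega^\infty\Sigma^{2\nu}\BP{n-1}$. Let $x\in\pi_{2\nu}W$ be the bottom class. Composing the Bocksteins for $v_1,\dots,v_{n-1}$ gives a map
$$\delta:\Sigma^{n+1}H\Z\to\Sigma^{2\nu}\BP{n-1}.$$
Chatham, Hahn and Yuan \cite{chy} study the $E_\infty$ ring $R_{n-1}=\Sigma^\infty W_+[x^{-1}]$, and ask which homotopy commutative ring maps $R_{n-1}\to E$ have $E_\infty$ lifts. Theorem 2 and Proposition \ref{hinf_prop} answer this for algebraically closed $k$. The $E_\infty$ maps correspond to the characters of $W$ which do not kill $x$. Thus each homotopy commutative ring map is congruent modulo $\m$ to exactly one $E_\infty$ map, and it lifts precisely when it is $H_\infty$.

At $p=2$, Sati and Westerland \cite[\S5.3]{sw} conjecture that their twisting can be obtained by composing $\delta$ with a map $\Sigma^{2\nu}\BP{n-1}\to gl_1\BP{n}$ which multiplies homotopy classes by $v_n$. Such a map would carry $x$ to a class which becomes a unit in $E_*$. For E-theory we have the following, at every prime.

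\begin{prop}
There is a map of spectra $\psi:\Sigma^{2\nu}\BP{n-1}\to gl_1E$ which carries $x$ to a unit of $E_*$, and for which $\psi\delta$ is a topological generator of $[\Sigma^{n+1}H\Z,gl_1E]\cong\Z_p$.
\end{prop}

\begin{proof}
We use three facts, for which see \cite{chy}. First, $W$ has even cells, so $K_*W$ is an even commutative Hopf algebra. Second, $L_{K(n)}R_{n-1}\neq0$. Third, $L_{K(n)}R_{n-1}$ is equivalent to the localization of $L_{K(n)}\Sigma^\infty W_+$ at a certain class $z$. In homology, $z$ comes from the augmentation ideal of $K_*K(\F_p,n)$, along the composite of $\delta$ with the Bockstein $\Sigma^nH\F_p\to\Sigma^{n+1}H\Z$.

It follows that neither $x$ nor $z$ is nilpotent in $K_*W$. By Lemma \ref{hopf_lem}(1) and Theorem 2, there are maps $\psi_1$ and $\psi_2$ with $\chi_{\psi_1}(x)\neq0$ and $\chi_{\psi_2}(z)\neq0$. The first carries $x$ to a unit. The second is nonzero on $\Sigma^nH\F_p$, so $\psi_2\delta$ is not divisible by $p$.

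Thus the maps $\psi$ with $\psi_*x\in\m E_*$ form a proper subgroup of $[\Sigma^{2\nu}\BP{n-1},gl_1E]$, and so do those with $\psi\delta\in p\Z_p$. A group is never the union of two proper subgroups, so some $\psi$ lies in neither.
\end{proof}

\end{document}
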